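# Ballistic spreading induced by nonlinearity in weakly disordered lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study analytically the one-dimensional Anderson model with cubic nonlinearity $\beta$ and weak disorder $W$, where the linear localization length is $l\propto W^{-2}$. For every fixed $\beta\ne0$ and every $\alpha<1/2$ we prove that there are finitely supported wave packets whose variance grows as $t^2$ up to the time $\exp(W^{-\alpha})$. The whole norm takes part in this motion. Transport over exponentially large distances persists for $|\beta|$ as small as $W^b$ with $b<2/3$, and it is also visible in averages over infinite time. The packets are specially prepared, and unlimited spreading at fixed $W$ is not claimed.

## I. Introduction

Anderson localization [1] has been observed for matter waves and for light in waveguide arrays [2]. In both settings the wave equation has a cubic term, which raises the question of how far this term can carry a packet beyond the localization length.

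García-Mata and Shepelyansky [3], following [4], studied this question for the discrete Anderson nonlinear Schrödinger equation (DANSE) and a related map. Their simulations show algebraic spreading up to $t=10^8$–$10^9$. In one dimension they proposed the law $\Delta n\sim(\beta l)^{2/5}t^{1/5}$ above a constant threshold $\beta_c$. Other simulations favor $t^{1/6}$ [5], while Basko's analysis predicts an eventual growth slower than any power [6].

The rigorous work on this problem has mainly limited the spreading. Close to the atomic limit, localization lasts for superpolynomial times [7,8]. For chains without linear hopping, the peak of a packet decays more slowly than any power of time [9]. The authors of [9] explain that the second moment is much harder to control, because a packet could travel without becoming dilute.

That solitons can resist disorder is an old idea of Kivshar, Gredeskul, Sánchez and Vázquez [10]. Bronski and Garnier developed it by perturbation theory around the integrable continuum equation [11]. Garnier's logarithmic decay of the velocity suggests a very long range, and so does the asymptotic analysis of the clean lattice in [12]. The closest theorems known to us cover polynomially long times, for a continuum soliton in a rapidly decaying potential [13] and for a lattice soliton without disorder [14].

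Here we prove an algebraic growth law for the DANSE itself. The law is $\Delta n\propto t$, it lasts for a time exponential in a power of $l$, and the nonlinearity it needs tends to zero with the disorder. To our knowledge, this is the first proof that the nonlinearity of this model carries a finite part of the norm beyond every power of $l$. The result concerns weak disorder and special initial states. It does not determine the evolution of the single-site state used in [3].

Section II states the results. Section III constructs one moving soliton with exponential accuracy. Section IV assembles the packet and proves the theorems, and Section V concludes.

## II. Model description and analytical estimates

The DANSE is
$$
i\dot\psi_n=E_n\psi_n+\beta|\psi_n|^2\psi_n+\psi_{n+1}+\psi_{n-1},\qquad \sum_{n\in\mathbb Z}|\psi_n|^2=1. \tag{1}
$$
The $E_n$ are independent and uniform in $[-W/2,W/2]$. At $\beta=0$ the localization length near the band center is $l\approx96/W^2$ [3]. We write $(\Delta n)^2$ for the variance of the distribution $|\psi_n|^2$.

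A heuristic estimate explains the scales. A soliton of width $1/h$ has norm $4h/|\beta|$, and its frequency lies at distance $h^2$ from the band. The largest potential it feels along a path of length $T$ is about $W\min(1,\sqrt{h\ln T})$. Its squared velocity $v^2$ must exceed this value. The motion drives the band at frequency $vh$, so the radiation should be of order $e^{-ch/v}$. With $h=W^b$ and $\ln T\sim h/v$ we get $\ln T\sim W^{-\alpha_*(b)}$, where
$$
\alpha_*(b)=\max\Big(\frac12-b,\ \frac{2-3b}{5}\Big). \tag{2}
$$

We prove that every smaller exponent is attained. In both theorems we fix $0<b<2/3$ and $0<\alpha<\alpha_*(b)$, take $W$ sufficiently small depending on $b$ and $\alpha$, and assume
$$
W^b\le|\beta|\le 1/W,\qquad T=\exp(W^{-\alpha}).
$$

**Theorem 1.** *There is a nonrandom $v\ge W^{2/3}$ with the following property. With probability at least $1-1/T$, there is a normalized state supported in $|n|\le W^{-3}$ whose evolution satisfies*
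$$
(\Delta n)^2=(1+o(1))\,v^2t^2\qquad\text{for all } W^{-4}\le t\le T. \tag{3}
$$
*A norm $1/2-o(1)$ lies near each of the points $\pm(1+o(1))vt$. The errors tend to zero uniformly as $W\to0$. The same holds for all normalized states supported in $|n|\le W^{-3}$ within $\ell^2$ distance $T^{-25}$ of this one. If $\alpha<1/2-b$, the conclusion holds for every potential with $|E_n|\le W/2$.*

**Theorem 2.** *With probability at least $1-1/T$, there is a normalized state with $\sum_n n^2|\psi_n(0)|^2\le W^{-6}$ such that*
$$
\liminf_{t\to\infty}\frac1t\int_0^t\sum_{|n|\le T}|\psi_n(t')|^2\,dt'\le\frac1T. \tag{4}
$$

For fixed $\beta\ne0$ of either sign, $b$ can be arbitrarily small, so every $\alpha<1/2$ is allowed.

Taking $t=T$ in (3) excludes every bound
$$
\Delta n\le C(l+|\beta|+n_0)^C\,t^{\gamma},\qquad\gamma<1,
$$
valid for all states supported in $|n|\le n_0$. In particular, neither $t^{1/5}$ nor $t^{1/6}$ is a general limit on spreading with a prefactor polynomial in $l$.

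## III. Results for one soliton

### A. Scaling and notation

Put $x=hn$ and $s=h^2t$, and substitute
$$
\psi_n=\frac{h}{\sqrt{|\beta|}}\times
\begin{cases}(-1)^ne^{i(2+h^2)t}\,u(x,s),&\beta<0,\\ e^{-i(2+h^2)t}\,\overline{u(x,s)},&\beta>0.\end{cases}
$$
Then (1) becomes
$$
i\partial_su=(\Lambda^2+U-|u|^2)u,\qquad \Lambda^2=1-\Delta_h,\qquad U=-\operatorname{sgn}(\beta)\,E_n/h^2,
$$
where $\Delta_hu=h^{-2}[u(x+h)-2u(x)+u(x-h)]$.

To use complex analysis we work with pairs $u=(u_+,u_-)$. A pair is called *real* if $u_-=\bar u_+$. With $\sigma=\operatorname{diag}(1,-1)$, the equation is
$$
\partial_su=F(u):=-i\sigma(\Lambda^2+U-u_+u_-)u. \tag{5}
$$
Its linearization is $DF(u)=-iA(u)$, where
$$
A(u)=A^0+\sigma B(u),\qquad A^0=\sigma(\Lambda^2+U),\qquad
B(u)=-\begin{pmatrix}2u_+u_-&u_+^2\\u_-^2&2u_+u_-\end{pmatrix}.
$$
For real $u$ we have $A^*\sigma=\sigma A$. The conserved mass and energy are
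$$
M=h\sum u_+u_-,\qquad \mathcal E=h\sum\big[u_-(\Lambda^2+U)u_+-\tfrac12(u_+u_-)^2\big].
$$
The normalization in (1) means $M=|\beta|/h$.

We use the scalar product $\langle f,g\rangle=h\sum\bar f\cdot g$ and the spaces $H^k$ with norms $\|f\|_k=\|\Lambda^kf\|$. Uniformly in $h$, $\|f\|_\infty\le C\|f\|_1$. The bilinear form $\omega(f,g)=h\sum(f_-g_+-f_+g_-)$ equals $\langle f,\sigma g\rangle$ when $f$ is real.

Fix an integer $r\ge1$. Let $\varepsilon$ be small, put $\eta=\varepsilon^{1/r}$, and assume
$$
\varepsilon^r\le h\le\eta,\qquad |\langle f,Ug\rangle|\le\eta\varepsilon^2\|f\|_1\|g\|_1. \tag{6}
$$
No smoothness or decay of $U$ is required. The constants $C,c$ depend only on $r$.

### B. The starting profile

Let $\phi=\sqrt2\operatorname{sech}x$. The continuum soliton is the pair
$$
\varphi_0=(e^{ipx},e^{-ipx})\,(1+\mu)\,\phi((1+\mu)x).
$$

**Lemma 1.** *There are $a_0>0$ and a pair $\varphi(x;\mu,p)=\varphi_0+O(h^2e^{-a_0|x|})$, holomorphic for $|\operatorname{Im}x|,|\mu|,|p|<a_0$ and real for real arguments, with the following properties. For $|\operatorname{Im}\theta|,|\operatorname{Im}q|\le a_0/2$ put*
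$$
\Phi_0=e^{i\theta\sigma}\varphi(x-q;\mu,p),\qquad e=(e_1,\dots,e_4)=(\partial_\theta,\partial_q,\partial_\mu,\partial_p)\Phi_0 .
$$
*If $U=0$, then*
$$
F(\Phi_0)=(2\mu+\mu^2+p^2)e_1+2p\,e_2+O(\varepsilon^4e^{-a_0|x-q|}). \tag{7}
$$
*If $U$ satisfies (6) and $\mu,p=O(\varepsilon)$, then*
$$
M(\Phi_0)=m_*+4\mu+O(\eta\varepsilon),\qquad
\mathcal E(\Phi_0)=\mathcal E_*+4(p^2-\mu^2)+O(\eta\varepsilon^2). \tag{8}
$$
*Here $m_*$ and $\mathcal E_*$ depend only on $h$ and $r$, and $m_*=4+O(h^2)$ is continuous in $h$.*

*Proof.* We need an approximate solution of
$$
-\Delta_h\varphi+[(1+\mu)^2+p^2]\varphi+2ip\sigma\varphi'-\varphi_+\varphi_-\varphi=0 .
$$
At $h=0$ it is solved by $\varphi_0$. Expand $\Delta_h$ in powers of $h^2$ and put $\varphi=\sum_{j<2r}h^{2j}\varphi_j$. Each $\varphi_j$ must solve the linearized differential equation, with a source built from the earlier terms.

We work in the invariant class $\varphi_-(x)=\varphi_+(-x)$. At $\mu=p=0$ the linearized operator is equivalent to $L_+\oplus L_-$, where
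$$
L_+=-\partial_x^2+1-3\phi^2,\qquad L_-=-\partial_x^2+1-\phi^2 .
$$
Its kernel is spanned by $(\phi',\phi')$ and $(\phi,-\phi)$, both orthogonal to our class. Hence it is invertible on the class. It remains invertible for small complex $\mu,p$ and with a small exponential weight.

This determines exponentially decaying $\varphi_j$ on the real axis. The linear differential equation continues them to a strip, and Gronwall's inequality on vertical segments preserves the decay. Taylor's formula leaves a residual $O(h^{4r})=O(\varepsilon^4)$, which proves (7).

For $U=0$, both $M(\Phi_0)$ and $\mathcal E(\Phi_0)$ are $h$-periodic in $q$, and are bounded and holomorphic in a fixed strip. They therefore equal their averages over $q$ up to $O(e^{-c/h})$. The averages differ from
$$
4(1+\mu)\qquad\text{and}\qquad 4(1+\mu)(1+p^2)-\tfrac43(1+\mu)^3
$$
by holomorphic functions of size $O(h^2)$. By (7), the first derivatives of the energy at $\mu=p=0$ are $O(\varepsilon^4)$. Finally, $U$ adds $O(\eta\varepsilon^2)$ to the energy. This gives (8). ∎

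### C. The linearized operator

Take real $\theta,q$ and $\mu=p=0$. Put $S=\Lambda^2+B(\Phi_0)$ and $A_*=\sigma S$.

We use Weinstein's inequality [15]. If the real functions $f,g\in H^1(\mathbb R)$ satisfy $f\perp\phi,\,x\phi$ and $g\perp\phi',\,(x\phi)'$, then
$$
\langle f,L_+f\rangle+\langle g,L_-g\rangle\ge c\,(\|f\|_{H^1}^2+\|g\|_{H^1}^2).
$$
The four conditions express $\omega$-orthogonality to the continuum tangent vectors $i\phi,\,-\phi',\,(x\phi)',\,ix\phi$.

Apply this inequality to the piecewise linear interpolant of a lattice function $\xi$. Interpolation preserves the gradient norm. It changes the other quadratic terms by $O(h)\|\xi\|_1^2$ and the four pairings by $O(h)\|\xi\|_1$. Hence
$$
\langle\xi,S\xi\rangle\ge c\|\xi\|_1^2\qquad\text{on }\ \mathcal K=\{\xi:\ \omega(e,\xi)=0\}. \tag{9}
$$
This holds first for real pairs, and then for all pairs by complexification. The matrix $\omega(e_j,e_k)$ has a bounded inverse, since $\int\phi(x\phi)'=-\int x\phi\phi'=2$.

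For a line $\Gamma=\kappa+i\mathbb R$, oriented downward, let $P[A]$ be the Riesz projector onto the spectrum of $A$ to the right of $\Gamma$. Then
$$
P[A]-P[A']=\frac1{2\pi i}\int_\Gamma(\zeta-A)^{-1}(A-A')(\zeta-A')^{-1}d\zeta. \tag{10}
$$
For $0<\kappa<1/2$ we have $P[A^0]=P^0:=\operatorname{diag}(1,0)$. Write $\Lambda_\zeta=(\Lambda^2+|\zeta|)^{1/2}$.

**Lemma 2.** *There are $\kappa\in(0,1/2)$ and $c_0>0$ such that the following hold whenever $\|\Lambda^{-1}(A-A_*)\Lambda^{-1}\|\le c_0$.*

*(a) On $\Gamma$, $\|\Lambda_\zeta(\zeta-A)^{-1}\Lambda_\zeta\|\le C$. The same holds with $\sigma\Lambda^2$ in place of $A_*$.*

*(b) If $e'$ and $e''$ are within $c_0$ of $e$ in $H^1$, the system*
$$
iAw+e'\lambda=R,\qquad\omega(e'',w)=0
$$
*has a unique solution $(w,\lambda)\in H^1\times\mathbb C^4$, and $\|w\|_1+|\lambda|\le C\|R\|_{-1}$.*

*(c) For $P=P[A_*]$ and real $\xi$,*
$$
\langle P\xi,\sigma P\xi\rangle\ge c\|\xi\|^2-C|\omega(e,\xi)|^2. \tag{11}
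$$

*Proof.* Let $\Pi$ project onto $\mathcal K$ along the span of $e$. It is bounded on $H^{\pm1}$ and satisfies $\Pi^*\sigma=\sigma\Pi$.

Differentiating (7) gives $A_*e=eJ+O(\varepsilon^4)$ with a nilpotent matrix $J$. Thus $\Pi A_*(1-\Pi)$ is $O(\varepsilon^4)$, and so is its $\sigma$-adjoint $(1-\Pi)A_*\Pi$. Therefore
$$
A_*=A_1\oplus J+O(\varepsilon^4),\qquad A_1=\Pi A_*|_{\mathcal K}.
$$

For $f,g\in\mathcal K$ we have $\langle f,\sigma A_1g\rangle=\langle f,Sg\rangle=:(f,g)_S$. By (9) this is a scalar product equivalent to that of $H^1$. The operator $A_1$ is self-adjoint for it, because $(f,A_1g)_S=\langle A_1f,\sigma A_1g\rangle$. The Lax–Milgram lemma gives
$$
\|A_1^{-1}g\|_1\le C\|g\|_{-1}. \tag{12}
$$
So $A_1$ has no spectrum in some interval $(-2\kappa,2\kappa)$.

For bounded $\zeta\in\Gamma$, the bound (a) for $A_1\oplus J$ follows from (12) and the identity
$$
(A_1-\zeta)^{-1}=[1+\zeta(A_1-\zeta)^{-1}]A_1^{-1}.
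$$
For $\sigma\Lambda^2$ the bound holds on all of $\Gamma$ by the spectral theorem. For large $\zeta$ it passes to $A_*$, since $\Lambda_\zeta^{-1}B\Lambda_\zeta^{-1}=O(1/|\zeta|)$. A Neumann series now gives (a) for all the stated $A$.

For $A_1\oplus J$ and $e'=e''=e$, the system in (b) is solved by $w=-iA_1^{-1}\Pi R$ and $e\lambda=(1-\Pi)R$. The general case is a small perturbation of this one.

For (c), put $[f]^2=(f,|A_1|^{-1}f)_S$. Interpolation between $\|\Pi f\|_S\le C\|f\|_1$ and (12) gives $[\Pi f]\le C\|f\|$. If $g$ lies in the positive spectral subspace of $A_1$, then $[g]^2=\langle g,\sigma g\rangle$ and
$$
\|g\|^2=\langle\Pi\sigma g,\sigma g\rangle=(\Pi\sigma g,A_1^{-1}g)_S\le C\|g\|\,[g].
$$
Thus $\langle g,\sigma g\rangle\ge c\|g\|^2$.

The conjugation $(\xi_+,\xi_-)\mapsto(\bar\xi_-,\bar\xi_+)$ anticommutes with $A_1$. A real $\xi\in\mathcal K$ is therefore the sum of its positive part $g$ and the conjugate of $g$, so $\|\xi\|\le2\|g\|$. This proves (11) for $A_1\oplus J$. By (10) and (a), the projectors of $A_1\oplus J$ and $A_*$ are bounded and differ by $O(\varepsilon^4)$, which finishes the proof. ∎

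### D. Exponential accuracy

Put $\mu=\varepsilon y_1$, $p=\varepsilon y_2$ and $z=(\theta,q,y_1,y_2)$. Then $D\Phi_0=e\Theta$ with $\Theta=\operatorname{diag}(1,1,\varepsilon,\varepsilon)$. The approximate motion in (7) is $\partial_s z=f_0$, where
$$
f_0=(2\mu+\mu^2+p^2,\ 2p,\ 0,\ 0).
$$
Let $\mathcal D_\rho$ be the complex $\rho$-neighborhood of $\mathbb R^2\times[-2,2]^2$ in the maximum norm.

We measure localization with the weight $\varrho=e^{a|x-\operatorname{Re}q|}$. For functions and operators, respectively, put
$$
|w|_k=\|\varrho w\|_k,\qquad |X|=\|\varrho X\varrho\| .
$$
Conjugation by $\varrho^{\pm1}$ leaves $U$ and $B$ unchanged. It changes $\Lambda^2$ by $O(a)$ as a map $H^1\to H^{-1}$, and $\varrho^{\pm1}e=e+O(a)$. Likewise, on $\mathcal D_a$ the objects $A(\Phi_0)$ and $e$ differ by $O(a+\varepsilon)$ from those of Section III C at $(\operatorname{Re}\theta,\operatorname{Re}q)$.

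Fix $a$ small enough for Lemma 2 to cover these changes. Parts (a) and (b) then hold throughout $\mathcal D_a$, with or without the weights. Weights at nearby points are comparable, so Cauchy estimates also hold in the weighted norms.

The next step is Neishtadt's iteration, as used for slow manifolds in [16].

**Lemma 3.** *On $\mathcal D_{3a/4}$ there are holomorphic $\Phi$ and $f$, real for real $z$, such that*
$$
|\Phi-\Phi_0|_1+|\Theta(f-f_0)|\le C\eta\varepsilon^2,\qquad |F(\Phi)-D\Phi\,f|_{-1}\le e^{-c/\varepsilon}. \tag{13}
$$
*Both $f$ and $e^{-i\theta\sigma}\Phi$ are independent of $\theta$.*

*Proof.* Write $R=F(\Phi)-D\Phi f$. For $(\Phi_0,f_0)$, equations (6) and (7) give $|R|_{-1}\le C\eta\varepsilon^2$. Given $(\Phi,f)$, use Lemma 2(b) to solve
$$
iA(\Phi_0)w+e\lambda=R,\qquad\omega(e,w)=0 .
$$
Put $\Phi'=\Phi+w$ and $f'=f+\Theta^{-1}\lambda$. The new residual is
$$
R'=[F(\Phi+w)-F(\Phi)-DF(\Phi_0)w]-Dw\,f'-D(\Phi-\Phi_0)\Theta^{-1}\lambda .
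$$

Suppose that the old and new iterates satisfy $|\Phi-\Phi_0|_1\le\varepsilon^2$ and $|f-f_0|\le\varepsilon$. The bracket contains only the cubic term and is at most $C\varepsilon^2|R|_{-1}$. Cauchy estimates for the other two terms give
$$
\sup_{\mathcal D_{\rho-d}}|R'|_{-1}\le C\frac{\varepsilon}{d}\sup_{\mathcal D_\rho}|R|_{-1}.
$$

Choose $d=2C\varepsilon$. Each step halves the residual, so the corrections $w$ and $\lambda$ sum to $O(\eta\varepsilon^2)$. This justifies the assumption on the iterates. After $\lfloor a/4d\rfloor$ steps we obtain (13). Uniqueness in Lemma 2(b) preserves reality and the dependence on $\theta$. ∎

We must also prevent the small residual from being amplified. For this we use the superadiabatic projectors of Nenciu and of Joye and Pfister [17], keeping track of their spatial localization. Below, $A=A(\Phi(z))$ and $\partial_f=f\cdot\nabla_z$.

**Lemma 4.** *On $\mathcal D_{a/4}$ there is a holomorphic projector $P(z)$ with $|P-P^0|\le C$ and*
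$$
|i\partial_fP-[A,P]|+\|P\,D\Phi\|\le e^{-c/\varepsilon}. \tag{14}
$$
*For real $z$ it satisfies (11), with $e=e(z)$.*

*Proof.* Starting from $X_0=0$, define
$$
P_k=P[A+X_k],\qquad X_{k+1}=-i[\partial_fP_k,P_k].
$$
Every family of projectors satisfies $[[\partial_fP,P],P]=\partial_fP$. Since $P_k$ commutes with $A+X_k$,
$$
i\partial_fP_k-[A,P_k]=[X_k-X_{k+1},P_k].
$$

While $|X_k|$ is small, the weighted resolvents are $O((1+|\zeta|)^{-1})$ by Lemma 2(a). Formula (10) and the bound $|B(\Phi)|\le C$ then give
$$
|P_k-P^0|\le C,\qquad |P_k-P_{k-1}|\le C|X_k-X_{k-1}| .
$$
As $f=O(\varepsilon)$, we have $|X_1|\le C\varepsilon$ on $\mathcal D_{5a/8}$. At later steps,
$$
\sup_{\mathcal D_{\rho-d}}|X_{k+1}-X_k|\le C\frac\varepsilon d\sup_{\mathcal D_\rho}|X_k-X_{k-1}| .
$$
Take $d=2C\varepsilon$ and stop on reaching $\mathcal D_{a/2}$. All the $X_k$ are $O(\varepsilon)$. The last projector $P=P[A+X]$ satisfies the first bound in (14).

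Next put $Y=P\,D\Phi$. Differentiate $F(\Phi)=D\Phi f+R$ and use the bound just proved. This gives
$$
(A+X)Y=i\partial_fY+iY\,Df+XY+O(e^{-c/\varepsilon}).
$$
Here and below, powers of $1/h$ are absorbed by decreasing $c$.

On the range of $P$, the inverse of $A+X$ is $(2\pi i)^{-1}\int_\Gamma\zeta^{-1}(\zeta-A-X)^{-1}d\zeta$, which is uniformly bounded. Since $f$, $Df$ and $X$ are $O(\varepsilon)$,
$$
\sup_{\mathcal D_{\rho-d}}\|Y\|\le C\frac\varepsilon d\sup_{\mathcal D_\rho}\|Y\|+Ce^{-c/\varepsilon}.
$$
Iterating from $\rho=a/2$ to $\rho=a/4$ proves the second bound in (14).

Finally, express $P-P^0$ and $P[A_*]-P^0$ by (10), with $A'=A^0$ and $A'=\sigma\Lambda^2$ respectively. For real $z$ the middle factors differ by $O(\varepsilon)$, and the resolvents differ by $O(\varepsilon/(1+|\zeta|))$. Hence $P=P[A_*]+O(\varepsilon)$. The vectors $e$ also change by $O(\varepsilon)$, so (11) persists. ∎

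## IV. Results for the wave packet

### A. A train of solitons

We write $\tilde O(Y)$ for a quantity bounded by $\varepsilon^{-C}Y$. Choose $\delta=e^{-c/\varepsilon}$ so that it bounds the errors in Lemmas 3 and 4.

Mass and energy give two approximate integrals of the slow motion:
$$
I_1=\frac{M(\Phi)-m_*}{4\varepsilon}=y_1+O(\eta),\qquad
I_2=\frac{\mathcal E(\Phi)-\mathcal E_*}{4\varepsilon^2}=y_2^2-y_1^2+O(\eta).
$$
These expansions follow from (8) and (13), and hold in $C^1$ by holomorphy. The pair $I=(I_1,I_2)$ is independent of $\theta$. Since $F$ conserves $M$ and $\mathcal E$, we have $\partial_fI=\tilde O(\delta)$.

At fixed $q$, the map $y\mapsto I$ is uniformly bi-Lipschitz on each of the squares
$$
Z_\pm=\{|y_1|\le1/10,\ |y_2\mp1|\le1/10\}.
$$
Each square contains exactly one point $y^\pm(q)=(0,\pm1)+O(\eta)$ with $I=(0,1)$. At this point the $q$-component of $f$ is
$$
g_\pm(q)=\pm2\varepsilon(1+O(\eta)).
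$$

Place $N\le\varepsilon^{-r}$ solitons at
$$
q_j^0=\Big(j-\frac{N+1}2\Big)L,\qquad L=\frac4a\ln\frac1\delta=O(1/\varepsilon),
$$
with parameters $z_j^0=(0,q_j^0,y^\pm(q_j^0))$. Choose the signs so that every minus sign lies to the left of every plus sign.

**Proposition.** *Assume (6) and $\varepsilon^{-1/r}\le\ln\tau\le\varepsilon^{-1+1/r}$. Let $u$ be a real solution of (5) with $\|u(0)-\sum_j\Phi(z_j^0)\|\le\tau^{-4}$. Then for $0\le s\le\tau$,*
$$
u=\sum_j\Phi(z_j(s))+\xi,\qquad\|\xi\|\le\tau^{-3},\qquad
q_j(s)=q_j^0\pm2\varepsilon s(1+O(\eta))+o(1). \tag{15}
$$
*Each $y_j$ stays in its square, and neighbors moving in the same direction remain at distance $L(1+O(\eta))$.*

*Proof.* We use the standard modulation method [15,18]. Choose the $z_j$ so that $\omega(e(z_j),\xi)=0$ for every $j$. In the variables $\Theta z_j$, the Jacobian of these conditions is close to the block-diagonal matrix with invertible blocks $-\omega(e,e)$. At $s=0$ the implicit function theorem therefore gives $z_j-z_j^0=\tilde O(\tau^{-4})$ and $\xi=\tilde O(\tau^{-4})$.

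The decomposition continues as long as
$$
\|\xi\|\le\tau^{-3},\qquad y_j\in Z_\pm,\qquad q_{j+1}-q_j\ge L/2. \tag{16}
$$
We show that these conditions improve for $s\le\tau$. Note that $\varepsilon^{-C}=\tau^{o(1)}$ and $\delta\le\tau^{-10}$.

Under (16), overlaps between different solitons are $\tilde O(\delta)$. Put $\rho_j=\partial_sz_j-f(z_j)$ and $\mathcal A=A^0+\sigma\sum_jB(\Phi(z_j))$. Then
$$
\partial_s\xi=-i\mathcal A\xi-\sum_jD\Phi(z_j)\rho_j+\tilde O(\delta+\|\xi\|^2). \tag{17}
$$
Differentiating the orthogonality conditions gives $\rho_j=\tilde O(\|\xi\|+\delta)$.

Write $P_j=P(z_j)$ and define
$$
G_j=P_j^*\sigma P_j-P^0,\qquad G=P^0+\sum_jG_j,\qquad Q=\langle\xi,G\xi\rangle .
$$
The functional $Q$ measures the norm held by the radiation. By Lemma 4, $|G_j|\le C$ with the weight centered at $q_j$.

To bound $Q$ from below, cut the lattice midway between neighboring solitons. Let $\xi_j$ be the restriction of $\xi$ to the $j$th cell. Localization gives
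$$
Q=\sum_j\langle P_j\xi_j,\sigma P_j\xi_j\rangle+\tilde O(\delta\|\xi\|^2),\qquad
\omega(e(z_j),\xi_j)=\tilde O(\delta\|\xi\|).
$$
Thus (11) yields $Q\ge c\|\xi\|^2$.

To differentiate $Q$, write $\mathcal L_A(G)=i(A^*G-GA)$ and $A_j=A(\Phi(z_j))$. The identity $A_j^*\sigma=\sigma A_j$ and the first bound in (14) give
$$
\partial_fG_j+\mathcal L_{A_j}(P^0+G_j)=O(\delta).
$$
Since $\mathcal L_{A^0}(P^0)=0$, we have $\mathcal L_{\mathcal A}(P^0)=\sum_j\mathcal L_{A_j}(P^0)$. By localization, $\mathcal L_{\mathcal A}(G_j)=\mathcal L_{A_j}(G_j)+\tilde O(\delta)$. Summing over $j$,
$$
\sum_j\partial_fG_j+\mathcal L_{\mathcal A}(G)=\tilde O(\delta).
$$

The second bound in (14) and localization give $G\,D\Phi(z_j)=\tilde O(\delta)$. This controls the terms with $\rho_j$ in (17). Also, $\partial_sG_j-\partial_fG_j=O(|\rho_j|)$. Altogether,
$$
\partial_sQ=\tilde O(\delta\|\xi\|+\|\xi\|^3)=\tilde O(\tau^{-9}).
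$$
Hence $Q=\tilde O(\tau^{-8})$ and $\xi=\tilde O(\tau^{-4})$. This improves the first condition in (16).

It follows that $\partial_sI(z_j)=\tilde O(\tau^{-4})$. Therefore $y_j=y^\pm(q_j)+\tilde O(\tau^{-3})$, which improves the second condition and gives
$$
\partial_sq_j=g_\pm(q_j)+\tilde O(\tau^{-3}).
$$

Neighbors with opposite signs move apart. For neighbors with the same sign, the delay $\int_{q_j}^{q_{j+1}}dq/|g_\pm(q)|$ changes by only $\tilde O(\tau^{-2})$. Their distance therefore stays equal to $L(1+O(\eta))$. This improves the last condition and proves (15). ∎

### B. Proof of Theorem 1

*Choice of parameters.* Take the even number $N=2\lceil|\beta|W^{-b}\rceil$. For any fixed $r$, continuity of $m_*=4+O(h^2)$ gives $h\in[W^b/20,\,W^b/4]$ with
$$
Nh\,m_*(h)=|\beta| .
$$
For the moment set $E_n=0$ for $|n|>T^{12}$.

Let $K$ be the largest value of $h^{-1}|\sum E_n|$ over intervals of at most $\lceil1/h\rceil$ sites. Divide the lattice into blocks of that length. On each block, summation by parts bounds $|h\sum U\bar fg|$ by $K$ times the maximum of $|\bar fg|$ plus $K$ times its total variation. The Sobolev inequality on each block and the Cauchy–Schwarz inequality over blocks then give
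$$
|\langle f,Ug\rangle|\le CK\|f\|_1\|g\|_1 .
$$

For every potential, $K\le CW^{1-2b}$. For the random potential, Hoeffding's inequality gives, on each interval,
$$
\mathbb P\Big(\Big|\sum E_n\Big|>W\sqrt{20\ln T/h}\Big)\le2T^{-20}.
$$
There are at most $CT^{12}/h$ relevant intervals. Thus, with probability at least $1-T^{-7}$,
$$
K\le CW^{1-3b/2-\alpha/2}. \tag{18}
$$

The condition $\alpha<\alpha_*(b)$ says exactly that at least one of the exponents $1-2b$ and $1-3b/2-\alpha/2$ exceeds $2\alpha$. Choose $\alpha'\in(\alpha,\alpha_*(b))$ so that this exponent also exceeds $2\alpha'$, using the first one whenever possible. Put
$$
\varepsilon=W^{\alpha'},\qquad\tau=T^6,\qquad v=2\varepsilon h .
$$
All hypotheses of the Proposition hold if $r$ is large enough, depending only on $b$ and $\alpha$.

Since $b+\alpha_*(b)<2/3$ and $2b+\alpha_*(b)<4/3$, we have
$$
v\ge W^{2/3},\qquad NL/h\le CW^{-7/3}. \tag{19}
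$$
The second quantity is the initial length of the train in lattice sites.

*The initial state.* Send the left half of the solitons to the left and the right half to the right. The train has mass $Nm_*+\tilde O(\delta)=|\beta|/h+\tilde O(\delta)$. Restrict it to $|n|\le W^{-3}$ and normalize it. These operations change it by $\tilde O(\delta)$. The Proposition therefore applies to this state, and to the perturbations of size $T^{-25}$ allowed in the theorem.

*Restoring the potential.* For any real potential, (1) implies
$$
\frac d{dt}\sum_n e^{2|n|}|\psi_n|^2\le4\sinh(1)\sum_ne^{2|n|}|\psi_n|^2 .
$$
For our data this gives
$$
\|e^{|n|}\psi(t)\|_{\ell^2}\le\exp(W^{-3}+3t). \tag{20}
$$
The cubic term has Lipschitz constant at most $3|\beta|$ on the unit ball. By (20) and Gronwall's inequality, the solutions for the full and truncated potentials differ by at most
$$
t\exp\big(W^{-3}+3t+3|\beta|t-T^{12}\big).
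$$
This is smaller than $T^{-18}$ for $t\le T^6$.

*The moments.* For $t\le T^6$ the true solution is thus the train (15) plus a remainder of $\ell^2$ norm at most $2T^{-18}$. The second moment of the remainder is $O(T^{-22})$ on $|n|\le T^7$. Outside this range it is negligible by (20) and the exponential decay of the solitons.

Each soliton carries norm $(1+o(1))/N$ and is exponentially localized around
$$
n=q_j/h=\pm vt(1+O(\eta))+O(W^{-7/3}).
$$
By (19), the last term and the soliton width are $o(vt)$ for $t\ge W^{-4}$. Half of the solitons move in each direction. Hence the first moment is $o(vt)$ and the second is $(1+o(1))v^2t^2$. This proves (3). If $\alpha<1/2-b$, the event (18) was not used. ∎

### C. Proof of Theorem 2

On the event (18), repeat the construction with all solitons moving to the right. For each integer $1\le m\le T^5$, the leftmost soliton passes the site $m$ at some time $t_m\le T^6$. The train keeps its length up to a factor $1+o(1)$. By (19) and the remainder estimate above,
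$$
\sum_n(n-m)^2|\psi_n(t_m)|^2\le W^{-6}. \tag{21}
$$

For this one solution, continued to all times, define
$$
p_m=\liminf_{t\to\infty}\frac1t\int_0^t\sum_{|n-m|\le T}|\psi_n(t')|^2dt' .
$$
Norm conservation and Fatou's lemma give $\sum_mp_m\le2T+1$. Therefore $p_m>1/T$ for at most $3T^2$ values of $m$. Moving the origin of time to $t_m$ does not change $p_m$.

Let $\mathcal G$ be the set of potentials for which the state required in Theorem 2 exists. It is a projection of a Borel set, so it is measurable for the completed probability measure. By (21), whenever (18) holds, all but $3T^2$ of the first $\lfloor T^5\rfloor$ translates of the potential belong to $\mathcal G$. Taking expectations and using translation invariance, we obtain
$$
\mathbb P(\mathcal G)\ge(1-T^{-7})(1-4T^{-3})\ge1-1/T. \qquad ∎
$$

## V. Conclusions

In the weakly disordered DANSE, any fixed nonlinearity carries the whole norm of suitable packets over distances $\exp(W^{-\alpha})$, for every $\alpha<1/2$. The variance grows ballistically throughout this range. An exponentially large range survives down to $|\beta|\approx W^{2/3}\propto l^{-1/3}$. Thus there is no threshold independent of $W$ below which all packets stay within a power of the localization length. Any general subballistic bound on the second moment must have constants that grow at least as a stretched exponential of $l$.

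Our packets travel without becoming dilute, so their participation number does not grow appreciably during the controlled time. They realize in the standard model the possibility raised in [9], that the second moment and the participation number behave quite differently.

The initial states of Theorem 1 fill a ball of exponentially small radius, and the theorems say nothing about typical packets. We have not proved that the exponent (2) is optimal. The question of unlimited algebraic spreading at fixed $W$ is not settled here.

## References

1. P. W. Anderson, Phys. Rev. **109**, 1492 (1958).
2. J. Billy et al., Nature **453**, 891 (2008); Y. Lahini et al., Phys. Rev. Lett. **100**, 013906 (2008).
3. I. García-Mata and D. L. Shepelyansky, *Delocalization induced by nonlinearity in systems with disorder*, Phys. Rev. E **79**, 026205 (2009).
4. D. L. Shepelyansky, Phys. Rev. Lett. **70**, 1787 (1993); A. S. Pikovsky and D. L. Shepelyansky, Phys. Rev. Lett. **100**, 094101 (2008).
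5. S. Flach, D. O. Krimer and Ch. Skokos, arXiv:0805.4693.
6. D. M. Basko, arXiv:1005.5033.
7. W.-M. Wang and Z. Zhang, arXiv:0805.3520; H. Cong, Y. Shi and Z. Zhang, arXiv:2006.04332.
8. L. Mi, Y. Sun, P. Wang and J. Zhao, arXiv:2612.26818.
9. W. De Roeck, L. Giacomin, A. Hannani and F. Huveneers, arXiv:2502.02344.
10. Yu. S. Kivshar, S. A. Gredeskul, A. Sánchez and L. Vázquez, Phys. Rev. Lett. **64**, 1693 (1990).
11. J. C. Bronski, J. Nonlinear Sci. **8**, 161 (1998); J. Garnier, SIAM J. Appl. Math. **58**, 1969 (1998).
12. O. F. Oxtoby and I. V. Barashenkov, arXiv:nlin/0610059.
13. D. Bambusi and A. Maspero, arXiv:1503.08608.
14. J. Bernier and E. Faou, arXiv:1805.03578.
15. M. I. Weinstein, SIAM J. Math. Anal. **16**, 472 (1985).
16. A. I. Neishtadt, J. Appl. Math. Mech. **48**, 133 (1984); V. Gelfreich and L. Lerman, Nonlinearity **15**, 447 (2002); K. U. Kristiansen and C. Wulff, arXiv:1208.4219.
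17. G. Nenciu, Commun. Math. Phys. **152**, 479 (1993); A. Joye and C.-E. Pfister, J. Math. Phys. **34**, 454 (1993).
18. J. Fröhlich, S. Gustafson, B. L. G. Jonsson and I. M. Sigal, arXiv:math-ph/0309053; Y. Martel, F. Merle and T.-P. Tsai, Duke Math. J. **133**, 405 (2006).
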